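\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\E{\mathbb E}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\eps{\varepsilon}
\newcommand\poly{\operatorname{poly}}
\newcommand\Opt{\operatorname{Opt}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}
\title{An algorithmic inverse theorem for the Gowers $U^{s+1}[N]$-norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a polylogarithmic-time algorithm for the inverse theorem for the Gowers $U^{s+1}[N]$-norm. To our knowledge this is new for every $s\geq2$. Given query access to a $1$-bounded function $f$ with $\|f\|_{U^{s+1}[N]}\geq\delta$, the algorithm finds a bounded-complexity nilsequence of degree at most $s$ that correlates with $f$, using $O_{s,\delta}((\log N)^s(\log\log N)^{s+1})$ queries and arithmetic operations. On any fixed nilmanifold it finds an orbit whose correlation with $f$ is within $\eps$ of the best possible. An arithmetic regularity decomposition can be computed at the same cost.
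\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The aim of this paper is to find, in time polynomial in $\log N$, the nilsequence whose existence is asserted by the inverse theorem for the Gowers norms on $[N]:=\{1,\dots,N\}$.

Let us first recall that theorem. Extend $f:[N]\to\C$ by zero, write $\Delta_hf(n):=f(n+h)\overline{f(n)}$, and define
\[
\|f\|_{U^{s+1}[N]}^{2^{s+1}}:=\frac{\sum_{n,h_1,\dots,h_{s+1}\in\Z}\Delta_{h_1}\cdots\Delta_{h_{s+1}}f(n)}{\sum_{n,h_1,\dots,h_{s+1}\in\Z}\Delta_{h_1}\cdots\Delta_{h_{s+1}}1_{[N]}(n)}.
\]
A \emph{nilsequence} of degree $\leq s$ is a function $n\mapsto F(g(n)\Gamma)$. Here $G/\Gamma$ is a filtered nilmanifold of degree $\leq s$, $F$ is a continuous function on it, and $g$ belongs to the group $\poly(G)$ of polynomial sequences; see \S\ref{notation} for the definitions. Polynomial phases $e(P(n))$, where $e(x):=e^{2\pi ix}$, are examples. So are smoothed versions of bracket phases such as $e(\beta n\lfloor\alpha n\rfloor)$.

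\begin{theorem}[Green, Tao and Ziegler \cite{gtz}]\label{inverse}
For $s\geq1$ and $\delta>0$ there are a finite collection $\mathcal M_{s,\delta}$ of filtered nilmanifolds of degree $\leq s$, with metrics, and constants $C_{s,\delta},c_{s,\delta}>0$ with the following property. If $f:[N]\to\C$ is $1$-bounded and $\|f\|_{U^{s+1}[N]}\geq\delta$, then
\[
|\E_{n\in[N]}f(n)\overline{F(g(n)\Gamma)}|\geq c_{s,\delta}
\]
for some $G/\Gamma\in\mathcal M_{s,\delta}$, some $g\in\poly(G)$ and some $1$-bounded $C_{s,\delta}$-Lipschitz function $F$.
\end{theorem}

For fixed $s$ and $\delta$, such a nilsequence can be specified to sufficient accuracy by $O(\log N)$ bits, and a guess can be checked by sampling. This suggests the following question.

\begin{question}\label{question}
Suppose that we may evaluate $f$ at points of our choice, and that $\|f\|_{U^{s+1}[N]}\geq\delta$. Can a nilsequence correlating with $f$ be found in time polynomial in $\log N$?
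\end{question}

The related results known to us are as follows.
\begin{enumerate}
\item Trying every candidate takes time $N^{O_{s,\delta}(1)}$.
\item For $s=1$ the task is to locate a large Fourier coefficient. This was done over $\mathbb F_2^n$ by Goldreich and Levin \cite{gl}, and over cyclic groups in \cite{mansour,ggims,ags}.
\item Over $\mathbb F_2^n$, the case $s=2$ was treated by Tulsiani and Wolf \cite{tw}. Algorithms with polynomial dependence on $\delta$ are now available \cite{cbadg,adgg}.
\item Kim, Li and Tidor \cite{klt} treated the case $s=3$ over finite fields. Here, as in the previous item, the objects sought are global polynomial phases.
\item Candela, Gonz\'alez-S\'anchez and Szegedy \cite{cgss} developed spectral algorithms for higher order Fourier analysis on general finite abelian groups. These work with matrices indexed by the group, so on $\Z/N\Z$ their cost is polynomial in $N$.
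\item Leng, Sah and Sawhney \cite{lss} proved Theorem \ref{inverse} with quasipolynomial bounds. This controls the complexity of the nilsequence, and does not address the cost of finding it.
\end{enumerate}
We know of no earlier answer to Question \ref{question} for any $s\geq2$.

We measure cost in \emph{steps}. A step is one of the following: a query returning a value $f(n)$ to a prescribed constant accuracy; the choice of a random point of an interval; or an arithmetic operation on integers with $O(\log N)$ bits. Each step therefore needs $(\log N)^{1+o(1)}$ bit operations. We assume throughout that $N\geq10$. Our main result answers Question \ref{question} for all $s$.

\begin{theorem}[Algorithmic inverse theorem]\label{main}
For each $s\geq1$ and $\delta>0$ there is a randomised algorithm with the following property. Given $N$ and query access to a $1$-bounded $f:[N]\to\C$ with $\|f\|_{U^{s+1}[N]}\geq\delta$, it takes
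\[
O_{s,\delta}\big((\log N)^s(\log\log N)^{s+1}\big)
\]
steps. It returns $G/\Gamma\in\mathcal M_{s,\delta}$, a $1$-bounded $C_{s,\delta}$-Lipschitz function $F$ from a fixed finite list, and $g\in\poly(G)$ with rational coefficients. With probability at least $0.99$ these satisfy
\[
|\E_{n\in[N]}f(n)\overline{F(g(n)\Gamma)}|\geq c_{s,\delta}/2.
\]
\end{theorem}

We deduce this from a stronger statement, in which the Gowers norm does not appear.

\begin{theorem}[Finding the best orbit]\label{best}
Let $G/\Gamma$ be a filtered nilmanifold of degree $\leq s$, let $F:G/\Gamma\to\C$ be continuous and $1$-bounded, and let $\eps>0$. There is a randomised algorithm which, given $N$ and query access to any $1$-bounded $f:[N]\to\C$, takes $O_{G/\Gamma,F,\eps}((\log N)^s(\log\log N)^{s+1})$ steps and returns $g\in\poly(G)$ with rational coefficients such that, with probability at least $0.99$,
\[
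|\E_{n\in[N]}f(n)\overline{F(g(n)\Gamma)}|\geq\sup_{g^*\in\poly(G)}|\E_{n\in[N]}f(n)\overline{F(g^*(n)\Gamma)}|-\eps.
\]
\end{theorem}

On the circle, for instance, this finds a real polynomial $P$ of degree $\leq s$ that nearly maximises $|\E_{n\in[N]}f(n)e(-P(n))|$. Since only $\eps$ is lost, the output in Theorem \ref{main} inherits any bounds on complexity and correlation that are known for Theorem \ref{inverse}, such as those of \cite{lss}. In \S\ref{deductions} we also compute an arithmetic regularity decomposition at the same cost.

The results have two limitations. First, the algorithm stores a finite amount of data depending on $s$ and $\delta$. Its existence is proved by compactness, and we give no bound for the implied constant in the running time. Second, we do not know whether the exponent of $\log N$ can be made independent of $s$.

\section{Strategy of the proof}

The algorithms for $s=1$ determine a frequency $\alpha$ one scale at a time. Knowing $e(\alpha n)$ on an interval of length $L$ amounts to knowing $\alpha$ to within $O(1/L)$. When $L$ is doubled, each candidate has boundedly many refinements, and Bessel's inequality keeps the list of candidates short.

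For $s\geq2$ the number of refinements is unbounded. Ignoring its discontinuities, the function
\begin{equation}\label{example}
\phi(n):=e(\beta n\lfloor n/M\rfloor)
\end{equation}
is a nilsequence on the Heisenberg nilmanifold, with complexity independent of $\beta$ and $M$. It equals $1$ for $0\leq n<M$ and $e(\beta n)$ for $M\leq n<2M$. Thus about $\log M$ new bits appear in a single doubling.

We deal with this by means of the central notion of \cite{gtz}, that of a \emph{symbol}. Two nilcharacters of degree $s$ have the same symbol if their quotient has degree less than $s$. It is shown in \cite[Lemma E.11, Corollary E.12]{gtz} that correlation on a dense subinterval forces equality of symbols on the whole interval. So although a doubling may reveal a great deal of new information, all of it has lower degree, and can be found by induction on $s$. The argument has five parts.

\begin{enumerate}
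\item (Nested intervals) Suppose that $f$ correlates with a nilsequence $\phi^*$. With probability bounded below, it does so on every dyadic interval containing a random point. We climb this chain of intervals, keeping a short list of nilsequences, one of which correlates with $\phi^*$ on the current interval.
\item (Extrapolation) On the next interval, $\phi^*$ agrees with that member of the list up to terms of lower degree. This is Proposition \ref{extrap}, a variant of the results of \cite{gtz} just mentioned.
\item (Apply induction) Using the algorithm for degree $s-1$, we build an explicit nilsequence $\psi$ that has almost the same correlation with $\phi^*$ as $f$ does. The method is the energy decrement argument of \cite{fk,ttv}, which was brought to this subject in \cite{tw}.
\item (Compression) The complexity of $\psi$ is much larger than that of $\phi^*$, and such a loss cannot be afforded $\log N$ times. We therefore replace $\psi$ by a new list of nilsequences on the original nilmanifold. The length and quality of this list do not depend on the complexity of $\psi$.
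\item (Optimisation) At the top of the chain we obtain some nilsequence that correlates with $f$. A further energy decrement and a final compression give a nearly optimal one.
\end{enumerate}

The main new ingredient is Proposition \ref{compress}, which makes part (4) possible. It says that a nearly optimal approximation to a known nilsequence on $[L]$ can be found among boundedly many candidates. Their coefficients are fixed rational polynomials in the known coefficients and in $1/L$. For example, on $[L]$ with $L=kM$, the function \eqref{example} is a function of $(n/L,\beta n\bmod1)$. This description has degree one, but its complexity grows with $k$. The Heisenberg description has bounded complexity, and its coefficients are built from $\beta$, $k/L$ and $k\beta/L$.

In \S\ref{outline} we prove Theorem \ref{best} assuming the two propositions. They are established in \S\S\ref{ultra}--\ref{compress-sec} with the ultralimit method of \cite{gtz}.

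\section{Basic notation}\label{notation}

For a finite interval $I\subset\Z$ we write $\ip uv_I:=\E_{n\in I}u(n)\overline{v(n)}$ and $\|u\|_I^2:=\ip uu_I$.

\textsc{Nilmanifolds.} Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$ and Lie algebra $\mathfrak g$. An element of $\mathfrak g$ is \emph{rational} if it lies in the $\Q$-span of $\log\Gamma$, and an element of $G$ is rational if its logarithm is. A subgroup is rational if it is connected and its Lie algebra has a rational basis; it then meets $\Gamma$ in a lattice. We call $G/\Gamma$ a \emph{filtered nilmanifold of degree $\leq s$} if it comes with rational subgroups
\[
G=G_0=G_1\supseteq G_2\supseteq\dots\supseteq G_{s+1}=\{1\},\qquad[G_i,G_j]\subseteq G_{i+j}.
\]
In degree $0$ it is a point.

Let $\poly(G)$ be the set of maps
\[
g(t)=\exp(X_0+X_1t+\dots+X_st^s),\qquad X_i\in\mathfrak g_i:=\log G_i.
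\]
Under pointwise multiplication this is a simply connected nilpotent Lie group, with graded Lie algebra $\bigoplus_i\mathfrak g_it^i$. By Taylor expansion \cite[Lemma B.9]{gtz} and the Baker--Campbell--Hausdorff formula, its elements restrict on $\Z$ to the usual polynomial sequences. We fix rational bases of the $\mathfrak g_i$ and call the coordinates of the $X_i$ the \emph{coefficients} of $g$. A map is \emph{rational polynomial} if it is given in these coordinates by polynomials over $\Q$. Examples are the group operations, the shift $(g,a)\mapsto g(\cdot+a)$, and $(g,\lambda)\mapsto D_\lambda g$, where
\[
D_\lambda g(t):=g(\lambda t).
\]

The elements with $g(\Z)\subseteq\Gamma$ form a lattice $\poly(\Gamma)$ in $\poly(G)$ \cite[Lemma C.1]{gtz}. We fix a bounded fundamental domain for it, as in Appendix \ref{computing}, and call the points of this domain \emph{reduced}. Any $g$ may be replaced by a reduced element without changing the orbit $n\mapsto g(n)\Gamma$.

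A \emph{model} is a filtered nilmanifold together with a continuous function $F:G/\Gamma\to\C$. We denote it simply by $F$, and write
\[
F_g(n):=F(g(n)\Gamma).
\]
A continuous function of finitely many nilsequences is again a nilsequence, with a model on the product nilmanifold.

Let $s\geq1$. The group $G_s$ is central. We say that $F$ has \emph{vertical frequency} $\xi$ if $F(zx)=e(\xi(z))F(x)$ for all $z\in G_s$, where $\xi:G_s\to\R$ is a continuous homomorphism taking integer values on $G_s\cap\Gamma$. The following facts are standard; compare \cite[\S6]{gtz}.

\begin{lemma}\label{vertical}
\textup{(i)} Every $1$-bounded model is a uniform limit of finite sums of $1$-bounded models that have vertical frequencies.

\textup{(ii)} For every $\xi$ there are continuous functions $\chi^1,\dots,\chi^d$ on $G/\Gamma$ with vertical frequency $\xi$ and $\sum_i|\chi^i|^2=1$.
\end{lemma}

\begin{proof}
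The torus $G_s/(G_s\cap\Gamma)$ acts freely on $G/\Gamma$. For (i), take Fej\'er means for this action. For (ii), fix $x\in G/\Gamma$. Extend the function $zx\mapsto e(\xi(z))$ continuously from the orbit of $x$ to $G/\Gamma$, and take its Fourier component of frequency $\xi$. The result does not vanish at $x$. By compactness, finitely many such functions have no common zero, and we normalise them.
\end{proof}

\textsc{Algorithms.} Put $J:=\lceil\log_2N\rceil$ and
\[
T_s:=J^s(\log J)^{s+1}.
\]
A \emph{dyadic interval} is a subset of $[2^J]$ of the form $a2^j+[2^j]$ with $a,j\geq0$ integers. An object is \emph{fixed} if it does not depend on $N$ or $f$. Implied constants may depend on fixed objects, and an algorithm may store a fixed finite amount of data.

An element of $\poly(G)$ is \emph{explicit} if its coefficients are known rationals with $O(J)$ bits. A nilsequence $F_g$ is explicit if $g$ is explicit and $F$ is a known member of a fixed finite set of models. A bounded function is \emph{accessible} if any of its values can be computed to any fixed accuracy in $O(1)$ steps. Thus $f$ is accessible, and so are sums and products of accessible functions.

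A procedure succeeds \emph{with high probability} if, for any fixed $A$, it can be made to fail with probability at most $J^{-A}$, at the cost of changing the implied constant in its running time. Every call to a procedure uses fresh randomness. By the union bound, $J^{O(1)}$ such calls all succeed with high probability.

Appendix \ref{computing} records some routine facts. Explicit nilsequences are accessible, and explicit elements can be reduced in $O(1)$ steps. The average of an accessible function over an interval can be estimated to any fixed accuracy in $O(T_0)$ steps, with high probability.

\section{The main argument}\label{outline}

We now state the two propositions on which the proof rests. Neither of them involves an algorithm.

\begin{proposition}[Extrapolation]\label{extrap}
Let $s\geq1$, let $F$ be a $1$-bounded model of degree $\leq s$ with vertical frequency $\xi$, and let $\chi^1,\dots,\chi^d$ be as in Lemma \ref{vertical}. For any $\eta,\eps>0$ there are a finite set $\mathcal M$ of $1$-bounded models of degree $\leq s-1$, an integer $Q$ and a constant $c>0$ with the following property. Let $I\subseteq I'$ be intervals with $|I'|\leq2|I|$, let $v:I'\to\C$ satisfy $|v|\leq2$, and let $g,g^*\in\poly(G)$ satisfy
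\begin{equation}\label{extrap-hyp}
|\ip{F_{g^*}}{F_g}_I|\geq\eta,\qquad|\ip v{F_{g^*}}_{I'}|\geq\eps.
\end{equation}
Then
\[
|\ip v{\chi^i_g\,e(\beta\,\cdot)\,\theta}_{I'}|\geq c
\]
for some $i\leq d$, some nilsequence $\theta$ with model in $\mathcal M$, and some $\beta=m/q+m'/|I'|$ with integers $0\leq m<q\leq Q$ and $|m'|\leq Q$.
\end{proposition}

\begin{proposition}[Compression]\label{compress}
Let $F'$ and $F$ be models on $G'/\Gamma'$ and $G/\Gamma$, and let $\eps>0$. There is a finite set $\mathcal R$ of rational polynomial maps $R:\poly(G')\times\R\to\poly(G)$ such that
\[
\max_{R\in\mathcal R}|\ip{F'_{g'}}{F_{R(g',1/L)}}_{[L]}|\geq|\ip{F'_{g'}}{F_{g^*}}_{[L]}|-\eps
\]
for every integer $L\geq1$, every reduced $g'\in\poly(G')$ and every $g^*\in\poly(G)$.
\end{proposition}

\begin{corollary}\label{white}
Fix a model $F$ and $\eps>0$. Given an explicit nilsequence $u$ and a dyadic interval $I$, one can find in $O(T_0)$ steps an explicit $g$ such that, with high probability,
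\[
|\ip u{F_g}_I|\geq\sup_{g^*}|\ip u{F_{g^*}}_I|-\eps.
\]
The bound on the number of bits of $g$ does not depend on the number of bits in the description of $u$.
\end{corollary}

\begin{proof}
Write $u=F'_{g'}$. Shift $I$ to $[L]$ and reduce $g'$. Compute $R(g',1/L)$ for each $R$ in the set given by Proposition \ref{compress} with accuracy $\eps/3$. Shift these candidates back, reduce them, and round them by Lemma \ref{routine}(ii), so that their correlations with $u$ change by at most $\eps/3$. Estimate each correlation to within $\eps/6$ and return the best candidate.
\end{proof}

The next two lemmas are forms of the energy decrement argument.

\begin{definition}
Let $\mathcal F$ be a family of functions on $I$. An \emph{$(\eps,c)$-detector} for $\mathcal F$ is a procedure that takes an accessible $v$ with $|v|\leq2$ and returns an explicit $1$-bounded nilsequence $\phi$. We require that if $|\ip v\theta_I|\geq\eps$ for some $\theta\in\mathcal F$, then $|\ip v\phi_I|\geq c$ with high probability.
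\end{definition}

\begin{lemma}[Energy decrement]\label{energy}
Fix $\eps,c>0$. Given an $(\eps,c)$-detector for $\mathcal F$ and an accessible $1$-bounded $u$, one can find an explicit $1$-bounded nilsequence $\psi$ such that, with high probability,
\[
|\ip{u-\psi}\theta_I|<\eps\qquad\text{for all }\theta\in\mathcal F.
\]
This takes $O(1)$ calls to the detector and $O(T_0)$ further steps. If the detector returns nilsequences of degree $\leq s$, then $\psi$ has degree $\leq s$.
\end{lemma}

\begin{proof}
Put $\psi_0:=0$. Given $\psi_t$, apply the detector to $v:=u-\psi_t$ to obtain $\phi$, and compute an estimate $z$ for $\ip v\phi_I$ to within $c/8$. If $|z|<7c/8$, return $\psi_t$. In this case $|\ip v\phi_I|<c$, so the conclusion holds.

Otherwise choose $\omega\in\{\pm1,\pm i\}$ with $\Re(\bar\omega z)\geq|z|/\sqrt2$. Then $\Re\ip v{\omega\phi}_I\geq c/4$. Put
\begin{equation}\label{update}
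\psi_{t+1}:=P(\psi_t+\tfrac c4\omega\phi),
\end{equation}
where $P$ is the nearest point projection from $\C$ to the unit disc. Since $P$ is $1$-Lipschitz and fixes the values of $u$,
\[
\|u-\psi_{t+1}\|_I^2\leq\|v-\tfrac c4\omega\phi\|_I^2\leq\|u-\psi_t\|_I^2-c^2/16.
\]
Hence there are at most $16/c^2$ updates. We impose this as a cut-off, so that the running time is controlled even if a call fails. Only finitely many models can arise for $\psi_t$, so $\psi_t$ is explicit.
\end{proof}

\begin{lemma}[Short lists]\label{short}
Fix a $1$-bounded model $F$ and $\eps>0$. Given an explicit $1$-bounded nilsequence $u$ and a dyadic interval $I$, one can find in $O(T_0)$ steps a list of at most $64/\eps^2$ explicit elements of $\poly(G)$ which has the following property with high probability. Whenever $|\ip u{F_{g^*}}_I|\geq2\eps$, some $g$ in the list satisfies $|\ip{F_g}{F_{g^*}}_I|\geq\eps^2/8$.
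\end{lemma}

\begin{proof}
Run the preceding iteration with $c=\eps/2$, omitting $P$ from \eqref{update}. Each $v=u-\psi_t$ is an explicit nilsequence, so Corollary \ref{white}, with accuracy $\eps/2$, can be used in place of the detector. It does not need the bound $|v|\leq2$. We obtain
\[
\psi=\frac\eps8\sum_{t=1}^k\omega_tF_{g_t},\qquad k\leq64/\eps^2,
\]
with $|\ip{u-\psi}{F_{g^*}}_I|<\eps$ for all $g^*$. If $|\ip u{F_{g^*}}_I|\geq2\eps$, then $|\ip\psi{F_{g^*}}_I|>\eps$. The absolute values of the coefficients of $\psi$ sum to at most $8/\eps$, so the list $g_1,\dots,g_k$ has the required property.
\end{proof}

We shall prove the following statement by induction on $s$.

\begin{quote}
$\Opt(s)$. Fix a $1$-bounded model $F$ of degree $\leq s$ and $\eps>0$. Given a dyadic interval $I$ and an accessible $1$-bounded $f$, one can find in $O(T_s)$ steps an explicit $g$ such that, with high probability, $|\ip f{F_g}_I|\geq\sup_{g^*}|\ip f{F_{g^*}}_I|-\eps$.
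\end{quote}

Theorem \ref{best} follows on extending $f$ by zero to $I=[2^J]$ and halving $\eps$. The statement $\Opt(0)$ is trivial, so let $s\geq1$ and assume $\Opt(s-1)$.

For the next three lemmas, fix a $1$-bounded model $F$ of degree $\leq s$ that has a vertical frequency, and fix $0<\delta\leq1$. Put
\[
B:=4096/\delta^2,\qquad\eta:=\delta^2/512.
\]
A \emph{list} will mean a set $\mathcal L$ of at most $B$ explicit elements of $\poly(G)$. It \emph{tracks} $g^*$ on $I$ if $|\ip{F_{g^*}}{F_g}_I|\geq\eta$ for some $g\in\mathcal L$.

\begin{lemma}[Apply induction]\label{local}
There is a fixed $c_1>0$ with the following property. Given a list $\mathcal L$ and dyadic intervals $I\subseteq I'$ with $|I'|\leq2|I|$, there is a $(\delta/4,c_1)$-detector on $I'$ for the family
\[
\{F_{g^*}:\mathcal L\text{ tracks }g^*\text{ on }I\}.
\]
It takes $O(T_{s-1})$ steps and returns nilsequences of degree $\leq s$.
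\end{lemma}

\begin{proof}
Let $\mathcal M,Q,c$ be given by Proposition \ref{extrap} with parameters $\eta$ and $\delta/4$, and let $v$ be the input. Consider each of the $O(1)$ choices of $g\in\mathcal L$, of $i$, of $\beta$ and of a model in $\mathcal M$. For each one, apply $\Opt(s-1)$ on $I'$ with accuracy $c/8$ to the function
\[
\tfrac12v\,\overline{\chi^i_g\,e(\beta\,\cdot)}.
\]
If $\theta'$ is the resulting nilsequence, record the candidate $\phi=\chi^i_g\,e(\beta\,\cdot)\,\theta'$.

Suppose that $v$ has correlation at least $\delta/4$ with a member of the family. By Proposition \ref{extrap}, some candidate then has $|\ip v\phi_{I'}|\geq3c/4$. Estimate all the correlations to within $c/8$ and return the best candidate. We may take $c_1=c/2$.
\end{proof}

\begin{lemma}[Doubling]\label{double}
Given $f,\mathcal L,I,I'$ as above, one can find in $O(T_{s-1})$ steps a list $\mathcal L'$ which has the following property with high probability. If $\mathcal L$ tracks $g^*$ on $I$ and $|\ip f{F_{g^*}}_{I'}|\geq\delta/2$, then $\mathcal L'$ tracks $g^*$ on $I'$.
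\end{lemma}

\begin{proof}
Lemmas \ref{energy} and \ref{local} give an explicit $1$-bounded $\psi$ with $|\ip{f-\psi}{F_{g^*}}_{I'}|<\delta/4$ for every $g^*$ that $\mathcal L$ tracks on $I$. For $g^*$ as in the statement we therefore have $|\ip\psi{F_{g^*}}_{I'}|\geq\delta/4$. Now apply Lemma \ref{short} to $\psi$ on $I'$ with $\eps=\delta/8$, noting that $64/\eps^2=B$ and $\eps^2/8=\eta$.
\end{proof}

The lists $\mathcal L$ and $\mathcal L'$ obey the same bounds $B$ and $\eta$. By the last sentence of Corollary \ref{white}, the number of bits does not grow either. Lemma \ref{double} can therefore be iterated any number of times with one fixed set of models and constants.

\begin{lemma}[Climbing the scales]\label{climb}
Given a dyadic interval $I$ and an accessible $1$-bounded $f$, one can find in $O(T_s)$ steps an explicit $1$-bounded nilsequence $\phi$ of degree $\leq s$ with the following property. If $|\ip f{F_{g^*}}_I|\geq\delta$ for some $g^*$, then $|\ip f\phi_I|\geq c_1/2$ with high probability.
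\end{lemma}

\begin{proof}
Choose $x\in I$ at random, and let $\{x\}=I_0\subset I_1\subset\dots\subset I_k=I$ be the dyadic intervals between $\{x\}$ and $I$. Let $\mathcal L_0$ consist of one fixed rational constant $g_0$ with $|F(g_0\Gamma)|\geq\frac12\sup|F|$. Use Lemma \ref{double} to pass from $\mathcal L_j$ on $I_j$ to $\mathcal L_{j+1}$ on $I_{j+1}$, for $0\leq j<k$. Finally, apply to $f$ the detector of Lemma \ref{local} for $\mathcal L_k$, taking both intervals to be $I$. One such run takes $O(JT_{s-1})$ steps.

To analyse it, fix $g^*$ as in the statement, and choose $|\omega|=1$ with $\Re\ip f{\omega F_{g^*}}_I\geq\delta$. Consider the maximal dyadic subintervals of $I$ on which the average of $\Re(f\overline{\omega F_{g^*}})$ is less than $\delta/2$. They are disjoint. If they cover a proportion $1-p$ of $I$, then $\delta\leq(1-p)\delta/2+p$, and so $p\geq\delta/2$. Thus with probability at least $\delta/2$ we have
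\[
|\ip f{F_{g^*}}_{I_j}|\geq\delta/2\qquad\text{for all }0\leq j\leq k.
\]

Suppose that this holds and that no subroutine fails. Then $|F_{g^*}(x)|\geq\delta/2$, so $|F_{g^*}(x)F_{g_0}(x)|\geq\delta^2/8$, and $\mathcal L_0$ tracks $g^*$ on $I_0$. By induction $\mathcal L_k$ tracks $g^*$ on $I$, and the run returns $\phi$ with $|\ip f\phi_I|\geq c_1$.

We can arrange that the subroutines of a run fail with total probability at most $\delta/4$. A run then succeeds with probability at least $\delta/4$. Perform $O(\log J)$ independent runs, estimate each correlation to within $c_1/4$, and return the best $\phi$. The total cost is $O(J\log J\cdot T_{s-1})=O(T_s)$.
\end{proof}

\begin{proof}[Proof of $\Opt(s)$]
Now let $F$ be any $1$-bounded model of degree $\leq s$, and let $0<\eps\leq1$. By Lemma \ref{vertical}, $F$ is within $\eps/4$ of a sum $F^1+\dots+F^m$ of $1$-bounded models with vertical frequencies. If $|v|\leq2$ and $|\ip v{F_{g^*}}_I|\geq\eps$, then $|\ip{v/2}{F^j_{g^*}}_I|\geq\eps/(4m)$ for some $j$. Apply Lemma \ref{climb} to $v/2$ and each $F^j$, with $\delta=\eps/(4m)$, and keep the output with the largest estimated correlation. This is an $(\eps,c)$-detector for $\{F_{g^*}:g^*\in\poly(G)\}$, for some fixed $c>0$.

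Lemma \ref{energy} then gives an explicit $\psi$ with $|\ip{f-\psi}{F_{g^*}}_I|<\eps$ for \emph{all} $g^*$. Apply Corollary \ref{white} to $\psi$. The resulting $g$ satisfies
\[
|\ip f{F_g}_I|\geq|\ip\psi{F_g}_I|-\eps\geq\sup_{g^*}|\ip\psi{F_{g^*}}_I|-2\eps\geq\sup_{g^*}|\ip f{F_{g^*}}_I|-3\eps.
\]
The cost is $O(T_s)$. Replacing $\eps$ by $\eps/3$ closes the induction.
\end{proof}

It remains to prove Propositions \ref{extrap} and \ref{compress}.

\section{Taking ultralimits}\label{ultra}

Each proposition says that a finite part of some countable collection suffices for all inputs. We argue by contradiction and pass to an ultralimit of counterexamples, using the language of \cite[Appendix A]{gtz}.

Fix a non-principal ultrafilter. Ordinary objects are called \emph{standard}, and ultralimits of sequences of them are \emph{limit} objects. The ultrapower of a set $X$ is ${}^*X$. A bounded limit vector differs by an infinitesimal $o(1)$ from a standard vector, its \emph{standard part}. In this section and the next two, $X\gg Y$ means that $X\geq cY$ for some standard $c>0$.

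Let $L$ be an unbounded limit integer. We call $\sigma\in{}^*\poly(G)$ \emph{smooth} if $D_L\sigma$ has bounded coefficients, and we then write $\sigma^\circ\in\poly(G)$ for the standard part of $D_L\sigma$. Thus $\sigma(n)$ is infinitesimally close to $\sigma^\circ(n/L)$ for $n\in[L]$. The smooth elements form a group, on which $\sigma\mapsto\sigma^\circ$ is a homomorphism.

Our one deep input is the factorisation theorem of Green and Tao \cite[Theorem 1.19]{gt-nil}, in the form given in \cite[Theorem D.4]{gtz}.

\begin{theorem}[Factorisation]\label{factor}
Let $G/\Gamma$ be a standard filtered nilmanifold and let $g\in{}^*\poly(G)$. Then $g=\sigma h\gamma$, where $\sigma,h,\gamma\in{}^*\poly(G)$ have the following properties.
\begin{enumerate}
\item $\sigma$ is smooth.
\item $h$ takes values in ${}^*H$ for a standard rational subgroup $H$ of $G$. For every standard subgroup $\Lambda$ of finite index in $H\cap\Gamma$, every standard continuous $\Psi$ on $H/\Lambda$, and every progression $P\subseteq[L]$ with $|P|\gg L$, we have
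\[
\E_{n\in P}\Psi(h(n)\Lambda)=\int_{H/\Lambda}\Psi+o(1).
\]
\item On limit integers, $\gamma$ takes values in ${}^*\Delta$ for a standard discrete group $\Delta$ containing $\Gamma$, and $n\mapsto\gamma(n)\Gamma$ has a standard period.
\end{enumerate}
\end{theorem}

We use the following notation with this theorem. Give $H$ the filtration $H_i:=H\cap G_i$, so that $h\in{}^*\poly(H)$. Since $\Gamma$ is cocompact, it has finite index in $\Delta$, and the elements of $\Delta$ are rational. Put
\[
\Lambda:=H\cap\bigcap_{r\in\Delta}r\Gamma r^{-1},\qquad Y:=H/\Lambda.
\]
Then $\Lambda$ has finite index in $H\cap\Gamma$. For a continuous $\Phi$ on $G/\Gamma$, a point $a\in G$ and $r\in\Delta$, define a continuous function on $Y$ by
\[
\Phi_{a,r}(x\Lambda):=\Phi(axr\Gamma).
\]
It depends on $r$ only through $r\Gamma$.

If $\Psi$ is a standard continuous function on $[0,1]\times\Delta/\Gamma\times Y$ and $I\subseteq[L]$ is an interval with $|I|\gg L$, then
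\begin{equation}\label{equi}
\E_{n\in I}\Psi(n/L,\gamma(n)\Gamma,h(n)\Lambda)=\E_{n\in I}\int_Y\Psi(n/L,\gamma(n)\Gamma,y)\,dy+o(1).
\end{equation}
To see this, split $I$ into a standard number of dense progressions on which $\gamma(n)\Gamma$ is constant and $n/L$ varies by at most a small standard $\kappa$. Apply property (2) on each one, and let $\kappa\to0$. In particular,
\begin{equation}\label{equi2}
\E_{n\in I}\Phi(g(n)\Gamma)=\E_{n\in I}\int_Y\Phi_{\sigma^\circ(n/L),\gamma(n)}+o(1).
\end{equation}

\section{Extrapolating the symbol}

In this section we prove Proposition \ref{extrap}, following the proof of \cite[Lemma E.11]{gtz}. By shifting, we may assume that $I'=[L]$. On $G^2/\Gamma^2$ define
\[
\Phi^0(x,y):=F(x)\overline{F(y)},\qquad\Phi^i(x,y):=F(x)\overline{\chi^i(y)}\quad(1\leq i\leq d).
\]
Each of these has vertical frequency $\xi'(z_1,z_2):=\xi(z_1)-\xi(z_2)$.

Let $H$ be a rational subgroup of $G^2$, and let $a,r$ be rational points of $G^2$. Let $\Lambda$ be a subgroup of finite index in $H\cap\Gamma^2$ that is contained in $r\Gamma^2r^{-1}$. If $e(\xi')$ is trivial on the central subgroup $H_s$, then $\Phi^i_{a,r}$ is $H_s$-invariant. It therefore defines a $1$-bounded model on $H/H_s\Lambda$, which has degree $\leq s-1$. There are countably many models of this kind. Enumerate them, together with the constant model $1$.

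Suppose that the proposition is false. For each $k$, choose a counterexample in which $\mathcal M$ consists of the first $k$ models, $Q=k$ and $c=1/k$. In the ultralimit we obtain $L,I,v,g,g^*$ satisfying \eqref{extrap-hyp}, with
\begin{equation}\label{null}
\ip{v\,\overline{\chi^i_g}}{e(\beta\,\cdot)\,\theta}_{[L]}=o(1)
\end{equation}
for every $i$, every $\beta=m/q+m'/L$ with standard $m,q,m'$, and every limit nilsequence $\theta$ with one of our models.

If $L$ is bounded, take $\theta=1$. Fourier inversion on $\Z/L\Z$ shows that every $v\overline{\chi^i_g}$ is infinitesimal on $[L]$. Hence so is $v$, which contradicts \eqref{extrap-hyp}.

Now let $L$ be unbounded, and apply Theorem \ref{factor} to write $(g^*,g)=\sigma h\gamma$ in $G^2$. By \eqref{equi2} and the first inequality in \eqref{extrap-hyp}, there are $a\in G^2$ and $r\in\Delta$ with $\int_Y\Phi^0_{a,r}\neq0$. Translation by $z\in H_s$ preserves this integral, and it also multiplies it by $e(\xi'(z))$. Thus $e(\xi')$ is trivial on $H_s$. Consequently, for rational $a$ and any $r\in\Delta$, the sequence $n\mapsto\Phi^i_{a,r}(h(n)\Lambda)$ is a limit nilsequence with one of our models.

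Since $\sum_i|\chi^i|^2=1$, we have
\[
\ip v{F_{g^*}}_{[L]}=\sum_{i=1}^d\ip{v\,\overline{\chi^i_g}}{F_{g^*}\overline{\chi^i_g}}_{[L]}.
\]
Choose $i$ for which the summand has size at least $\eps/d$. Let $q$ be the period of $\gamma(n)\Gamma^2$. Partition $[L]$ into a standard number of sets $P$, each the intersection of a residue class modulo $q$ with a short interval of values of $n/L$. If the intervals are short enough, there are rational $a_P\in G^2$ and $r_P\in\Delta$ such that
\[
|F_{g^*}(n)\overline{\chi^i_g(n)}-\theta_P(n)|\leq\frac\eps{4d}\quad(n\in P),\qquad\theta_P(n):=\Phi^i_{a_P,r_P}(h(n)\Lambda).
\]
As $|v|\leq2$, it follows that $|\ip{v\overline{\chi^i_g}}{1_P\theta_P}_{[L]}|\gg1$ for some $P$.

Finally, $1_P$ can be approximated in $L^1([L])$, to any standard accuracy, by a standard linear combination of the phases $e((m/q+m'/L)n)$. This contradicts \eqref{null}, and Proposition \ref{extrap} is proved.

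\section{Compressing a nilsequence}\label{compress-sec}

We turn to Proposition \ref{compress}. The joint orbit of the known sequence $g'$ and the unknown sequence $g^*$ equidistributes, after factorisation, in a subgroup $H$ of $G'\times G$. We shall lift the known part to $H$ by a polynomial formula, and average over the kernel of the projection to $G'$. The averaging removes all dependence on the choice of lift.

We need two lemmas. In both, $H$ is a rational subgroup of $G'\times G$ with the induced filtration, and $\pi':H\to G'$ and $\pi'':H\to G$ are the projections.

\begin{lemma}[A polynomial lift]\label{lift}
There is a rational polynomial map $S:\poly(G')\to\poly(H)$ that commutes with $D_\lambda$ for all $\lambda>0$ and satisfies
\[
\pi'S(xy)=\pi'(S(x))\,y\qquad\text{for }x\in\poly(G'),\ y\in\pi'\poly(H).
\]
\end{lemma}

\begin{proof}
The subgroup $A:=\pi'\poly(H)$ has Lie algebra $\mathfrak a_0=\bigoplus_i\pi'(\mathfrak h_i)t^i$, which is graded and rational. In a graded rational nilpotent Lie algebra, the normaliser of a proper graded rational subalgebra is graded, rational and strictly larger. We can therefore find homogeneous rational elements $X_1,\dots,X_m$ such that each $\mathfrak a_j:=\mathfrak a_{j-1}\oplus\R X_j$ is a subalgebra containing $\mathfrak a_{j-1}$ as an ideal, and $\exp\mathfrak a_m=\poly(G')$.

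Every $x\in\exp\mathfrak a_j$ is uniquely of the form $\exp(uX_j)x_1$ with $x_1\in\exp\mathfrak a_{j-1}$. Here $u$ is the $X_j$-coordinate of $\log x$, so $u$ and $x_1$ are rational polynomial functions of $x$. By iteration, every $x\in\poly(G')$ has a unique expression
\[
x=\exp(u_mX_m)\cdots\exp(u_1X_1)\,\rho(x),\qquad\rho(x)\in A,
\]
and $\rho$ is rational polynomial. Uniqueness gives $\rho(xy)=\rho(x)y$ for $y\in A$. It also gives $\rho D_\lambda=D_\lambda\rho$, because $D_\lambda$ is an automorphism that preserves $A$ and scales each $X_j$.

For each $i$, choose a rational linear right inverse of $\pi':\mathfrak h_i\to\pi'(\mathfrak h_i)$. Applying these to the coefficients of the logarithm defines a rational polynomial map $\iota:A\to\poly(H)$. It commutes with dilations, and $\pi'\iota$ is the identity. Take $S:=\iota\circ\rho$.
\end{proof}

The kernel $K:=\ker\pi'$ is a rational normal subgroup of $H$. Let $\Lambda$ be a lattice of rational points in $H$, and put $Y=H/\Lambda$. For $\Psi\in C(Y)$ define
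\[
\Pi\Psi(x\Lambda):=\int_{K/(K\cap\Lambda)}\Psi(xk\Lambda)\,dk.
\]
This is the average of $\Psi$ for the unique $K$-invariant probability measure on the compact orbit $Kx\Lambda$. The function $\Pi\Psi$ is continuous and $K$-invariant, and $\int_Y\Pi\Psi=\int_Y\Psi$.

\begin{lemma}[Averaging over the kernel]\label{kernel}
Let $\mathcal C\subset C(Y)$ be compact and let $\kappa>0$. There is a probability measure $\nu$, supported on finitely many rational points of $K$, such that
\[
\Big|\int\Psi(ky)\,d\nu(k)-\Pi\Psi(y)\Big|\leq\kappa\qquad\text{for all }\Psi\in\mathcal C,\ y\in Y.
\]
\end{lemma}

\begin{proof}
The nilpotent group $K$ is amenable. Let $\nu_j$ be the normalised Haar measures on a sequence of compact left F{\o}lner sets. Suppose that $y_j\to y$, and consider the images of $\nu_j$ under $k\mapsto ky_j$. Any weak limit of these is $K$-invariant. It projects to a point mass on $H/K\Lambda$, so it is supported on $Ky$, and is therefore the invariant measure of that orbit.

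Since $\Pi\Psi$ is continuous, it follows that $\int\Psi(ky)\,d\nu_j(k)\to\Pi\Psi(y)$ uniformly in $y$. All the operators involved are contractions, so the convergence is also uniform for $\Psi\in\mathcal C$. Fix a large $j$, and use equicontinuity to replace $\nu_j$ by a measure on finitely many rational points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compress}]
We may assume that $g^*$ is reduced. There are countably many rational polynomial maps. If the proposition fails, take for each $k$ a counterexample to the first $k$ of them, and pass to the ultralimit. We obtain a limit integer $L$, and $g',g^*$ with bounded coefficients, such that
\begin{equation}\label{bad}
|\ip{F'_{g'}}{F_{R(g',1/L)}}_{[L]}|\leq|\ip{F'_{g'}}{F_{g^*}}_{[L]}|-\eps
\end{equation}
for every standard rational polynomial map $R$. If $L$ is bounded, this fails when $R$ is a rational constant close to the standard part of $g^*$. So $L$ is unbounded.

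\emph{Step 1: normalising the factorisation.} Apply Theorem \ref{factor} in $G'\times G$ to write
\[
(g',g^*)=\sigma h\gamma,
\]
and let $H,\Delta,\Lambda,Y$ be as in \S\ref{ultra}. We mark first and second components by one and two primes, so that $\gamma=(\gamma',\gamma'')$, for example.

Since $\poly(\Lambda)$ is cocompact in $\poly(H)$, there is $\zeta\in{}^*\poly(\Lambda)$ such that $h\zeta^{-1}$ has bounded coefficients. Replace $h,\gamma$ by $h\zeta^{-1},\zeta\gamma$. This changes neither $h(n)\Lambda$ nor $\gamma(n)(\Gamma'\times\Gamma)$, so \eqref{equi} and \eqref{equi2} still hold.

Now $\gamma=h^{-1}\sigma^{-1}(g',g^*)$ has bounded coefficients. Its values at standard integers are bounded points of ${}^*\Delta$, and hence are standard and rational. By interpolation, $\gamma$ is a standard polynomial with rational coefficients.

\emph{Step 2: lifting.} With $S$ as in Lemma \ref{lift}, define
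\[
\tilde h:=S(g'\gamma'^{-1})=S(\sigma'h'),\qquad\tau:=S(\sigma'),\qquad\tilde\sigma:=\sigma\tau^{-1}.
\]
Since $D_L\tau=S(D_L\sigma')$ is bounded, both $\tau$ and $\tilde\sigma$ are smooth. Lemma \ref{lift} gives $\pi'\tilde h=\pi'(\tau h)$, so
\begin{equation}\label{coset}
\tilde h(n)\in{}^*K\,\tau(n)h(n)\qquad\text{for all }n.
\end{equation}
For $k\in K$, the first component of $\tilde\sigma k\tilde h\gamma$ is therefore $\sigma'h'\gamma'=g'$. Its second component is
\begin{equation}\label{gk}
g_k:=\tilde\sigma''\cdot\pi''\big(k\,S(g'\gamma'^{-1})\big)\cdot\gamma''\in{}^*\poly(G).
\end{equation}

\emph{Step 3: averaging.} Let $\Phi(x',x):=F'(x')\overline{F(x)}$. The functions $\Phi_{\tilde\sigma^\circ(t),r}$, with $t\in[0,1]$ and $r\in\Delta$, form a compact subset of $C(Y)$. Take $\nu$ from Lemma \ref{kernel} with $\kappa=\eps/4$. Then
\[
\int\ip{F'_{g'}}{F_{g_k}}_{[L]}\,d\nu(k)=\E_{n\in[L]}\int\Phi_{\tilde\sigma^\circ(n/L),\gamma(n)}(k\tilde h(n)\Lambda)\,d\nu(k)+o(1).
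\]
By Lemma \ref{kernel}, \eqref{coset} and the $K$-invariance of $\Pi\Psi$, this lies within $\eps/4+o(1)$ of
\[
\E_{n\in[L]}\big(\Pi\Phi_{\tilde\sigma^\circ(n/L),\gamma(n)}\big)\big(\tau^\circ(n/L)h(n)\Lambda\big).
\]
Now apply \eqref{equi}. The point $\tau^\circ(t)$ lies in $H$, and so preserves the measure on $Y$. Also $\Pi$ preserves integrals, and $\sigma^\circ=\tilde\sigma^\circ\tau^\circ$. Up to $o(1)$, the last average therefore equals
\[
\E_{n\in[L]}\int_Y\Phi_{\tilde\sigma^\circ(n/L),\gamma(n)}=\E_{n\in[L]}\int_Y\Phi_{\sigma^\circ(n/L),\gamma(n)}.
\]
By \eqref{equi2} this is $\ip{F'_{g'}}{F_{g^*}}_{[L]}+o(1)$. Hence some standard rational $k\in K$ satisfies
\begin{equation}\label{good}
|\ip{F'_{g'}}{F_{g_k}}_{[L]}|\geq|\ip{F'_{g'}}{F_{g^*}}_{[L]}|-\eps/3.
\end{equation}

\emph{Step 4: the formula.} Choose a standard $\sigma_0\in\poly(G)$ with rational coefficients close to those of $(\tilde\sigma'')^\circ$, and define
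\[
R(x,\lambda):=D_\lambda\sigma_0\cdot\pi''\big(k\,S(x\gamma'^{-1})\big)\cdot\gamma''.
\]
This is a standard rational polynomial map. By \eqref{gk}, the point $R(g',1/L)(n)$ is obtained from $g_k(n)$ by multiplying on the \emph{left} by $\sigma_0(n/L)\tilde\sigma''(n)^{-1}$. For a suitable $\sigma_0$, this factor lies in any prescribed neighbourhood of the identity, for all $n\in[L]$. Since $F$ is continuous and $G/\Gamma$ is compact, we can ensure that replacing $g_k$ by $R(g',1/L)$ changes the left side of \eqref{good} by at most $\eps/3$. This contradicts \eqref{bad}.
\end{proof}

The proof of Theorem \ref{best} is now complete.

\section{The inverse theorem and the regularity lemma}\label{deductions}

\begin{proof}[Proof of Theorem \ref{main}]
Write $c=c_{s,\delta}$. For each nilmanifold in $\mathcal M_{s,\delta}$, the Arzel\`a--Ascoli theorem gives a finite $c/6$-net in the set of $1$-bounded $C_{s,\delta}$-Lipschitz functions. Apply Theorem \ref{best} with $\eps=c/6$ to each member of each net. By Theorem \ref{inverse}, one of the outputs has correlation at least $2c/3$ with $f$. Estimate all the correlations to within $c/12$ and return the best output. As in $\Opt(s)$, every stage succeeds with high probability.
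\end{proof}

We finish with an algorithmic form of the arithmetic regularity lemma of Green and Tao \cite{gt-reg}, in the version that makes no irrationality requirement. The function $\delta(\cdot)$ below plays the part of the usual growth function.

\begin{corollary}[Algorithmic regularity lemma]
Fix $s\geq1$ and $\eps>0$, and assign a number $\delta(F)>0$ to each model $F$ of degree $\leq s$. Given query access to a $1$-bounded $f:[N]\to\C$, one can find in $O(T_s)$ steps explicit $1$-bounded nilsequences $\psi=F_g$ and $\psi'$, of degree $\leq s$, such that with high probability
\[
\|\psi'-\psi\|_{[N]}\leq\eps,\qquad\|f-\psi'\|_{U^{s+1}[N]}\leq\delta(F).
\]
\end{corollary}

\begin{proof}
We construct $\psi^{(0)}=0,\psi^{(1)},\psi^{(2)},\dots$ in turn. Suppose that $\psi^{(j-1)}$ has model $F$. Applying Theorem \ref{main} to $v/2$ gives a procedure which, if $|v|\leq2$ and $\|v\|_{U^{s+1}[N]}\geq\delta(F)$, returns $\phi$ with $|\ip v\phi_{[N]}|\geq c$. We may assume that $c\leq\eps^2/16$.

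Run the iteration of Lemma \ref{energy} on $[N]$, with $u=f$ and starting from $\psi^{(j-1)}$. In each round, test both the output of this procedure and the function $(\psi_t-\psi^{(j-1)})/2$. Make an update if either has estimated correlation at least $7c/8$ with $f-\psi_t$, and stop otherwise. The energy $E_j:=\|f-\psi^{(j)}\|_{[N]}^2$ never exceeds $1$, so there are at most $16/c^2$ updates. The result $\psi^{(j)}$ satisfies
\[
\|f-\psi^{(j)}\|_{U^{s+1}[N]}<\delta(F),\qquad|\ip{f-\psi^{(j)}}{\psi^{(j)}-\psi^{(j-1)}}_{[N]}|\leq\eps^2/8.
\]
Expanding $E_{j-1}$, we deduce that
\[
\|\psi^{(j)}-\psi^{(j-1)}\|_{[N]}^2\leq E_{j-1}-E_j+\eps^2/4.
\]
The left side is therefore at most $\eps^2/2$ for some $j\leq\lceil4/\eps^2\rceil$. Estimate it to within $\eps^2/4$ for each $j$ in this range. For the $j$ with the smallest estimate, return $\psi=\psi^{(j-1)}$ and $\psi'=\psi^{(j)}$. The number of stages is bounded and each stage has finitely many possible models, so the total cost is $O(T_s)$.
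\end{proof}

\appendix
\section{Computing with nilsequences}\label{computing}

A simply connected nilpotent Lie group with a lattice has Mal'cev coordinates \cite[Appendix A]{gt-nil}. These identify the group with $\R^m$ and the lattice with $\Z^m$, and they are related to exponential coordinates by polynomials over $\Q$. Right multiplication by the $k$th power of the $j$th generator of the lattice adds $k$ to the $j$th coordinate and leaves the earlier coordinates unchanged. Hence $m$ successive roundings move any point into the fundamental domain $[0,1)^m$.

We apply this both to $\Gamma\leq G$ and to $\poly(\Gamma)\leq\poly(G)$. Elements of $\poly(\Gamma)$ have rational coefficients, by interpolation, so this lattice defines the rational structure that we have been using.

\begin{lemma}\label{routine}
Fix a model $F$ of degree $\leq s$ and $\kappa>0$.
\begin{enumerate}
\item[(i)] An explicit $g$ can be shifted by an integer of size at most $2^J$, and reduced, in $O(1)$ steps.
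\item[(ii)] If $g$ is reduced and $\tilde g$ is obtained by rounding its coefficients to $sJ+O_{F,\kappa}(1)$ binary places, then $|F_g-F_{\tilde g}|\leq\kappa$ on $[2^J]$.
\item[(iii)] If $g$ is explicit, then $F_g$ is accessible.
\item[(iv)] The average of an accessible function over an interval can be estimated to within $\kappa$ in $O(\log J)$ steps, with high probability.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) needs only a bounded number of roundings and evaluations of fixed rational polynomials.

For (ii), suppose that the coefficients change by at most $\lambda\leq1$. The coefficients of $\tilde gg^{-1}$ are polynomials in those of $g$ and $\tilde g$, and vanish when $\tilde g=g$. Since $g$ is bounded, they are $O(\lambda)$. Thus $\log(\tilde g(n)g(n)^{-1})=O(\lambda2^{sJ})$ for $n\in[2^J]$, and the claim follows from the uniform continuity of $F$.

For (iii), compute $g(n)$ and move it into the fundamental domain for $\Gamma$. Then read an approximate value of $F$ from a fixed finite table.

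For (iv), average approximate values at $O(\log J)$ independent random points and apply Hoeffding's inequality.
\end{proof}

\end{document}
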